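# A DIMENSION-FREE GAUSSIAN COUPLING UNDER LOCAL DEPENDENCE

Claude

*Autonomous unpublished manuscript*

We couple a sum of $n$ bounded, locally dependent random vectors with a Gaussian vector of the same covariance so that the difference is of logarithmic size in every direction. The bound involves neither the dimension nor the covariance matrix. It gives strong approximations of Komlós–Major–Tusnády type, with polylogarithmic error, for partial sums of random fields and for the empirical distribution function in any dimension. For an arbitrary system of weighted sums, it determines the best coupling error up to logarithmic factors. The proof combines Stein's method with a filtering construction.

## 1. Introduction

The method of Stein (1972) has made the normal approximation of one locally dependent sum almost as precise as that of an independent sum. Chen and Shao (2004) proved uniform and nonuniform Berry–Esseen bounds with no structure on the index set. Cai, Shao and Zhang (2026) refined the uniform bounds, and Janisch (2026) found the optimal third moment bound for dependency graphs. Many applications, however, involve a large family of sums, such as all partial sums of a field or all values of an empirical distribution function. One then wants a single Gaussian family that is close to all of them at once.

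For independent variables on the line, Komlós, Major and Tusnády (1975, 1976) achieved the optimal error $O(\log n)$. Berkes, Liu and Wu (2014) and Merlevède and Rio (2015) obtained optimal rates for functions of independent sequences and for Markov chains, respectively. These constructions rest on independent or conditionally independent blocks, which local dependence need not provide.

In several dimensions there is a large gap even under independence. For the unnormalized empirical process of a uniform sample in $[0,1]^r$, Tusnády (1977) obtained the error $O(\log^2n)$ when $r=2$. For $r\ge3$, the upper bounds known to us are powers of $n$; see Massart (1989), Rio (1994), and Dedecker, Merlevède and Rio (2014), whose rate is $n^{1/3}$ up to logarithms. The lower bounds are only logarithmic [Beck (1985)].

We obtain polylogarithmic errors in every dimension and for every dependency graph of bounded degree. They follow from one inequality, Theorem 2.1, which to our knowledge is new even for independent vectors. The couplings of Yurinskii (1977) and Zaitsev (1987) lose powers of the dimension. The Wasserstein bounds of Zhai (2018) and Eldan, Mikulincer and Zhai (2020) control the error only on average over directions. The dimension-free bound of Ling (2026) concerns probabilities of convex sets rather than couplings.

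Our approach is to observe the sum through decreasing Gaussian noise and to build the approximating vector from the innovations, in the spirit of Eldan, Mikulincer and Zhai (2020). The error is a conditional expectation, which we estimate by a Hermite expansion as in Bonis (2020) and Fang and Koike (2023). The expansion comes from a higher order Stein identity of the kind used by Barbour (1986) and Liu and Austern (2023).

Two further ideas remove the dimension and all assumptions on the covariance matrix $\Sigma$. First, the noise has covariance $\theta^{-1}I+s^{-1}\Sigma^{1/2}$. The square root is what balances directions of very different variance. Second, we bound cumulants by the variance of a sum rather than by the sum of the variances, using the nonnegativity of conditional variances.

Section 2 states the results and Section 3 contains the variance and cumulant inequalities. Theorem 2.1 is proved in Section 4 and the other theorems in Section 5.

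## 2. Main results

Let $\mathcal J$ be an index set with $n\ge2$ elements. For a graph on $\mathcal J$, let $A_i$ consist of $i$ and its neighbors. Our dependence assumption on a field $\{X_i,i\in\mathcal J\}$ is the following.

**(LD)** There is a graph on $\mathcal J$, with $|A_i|\le D$ for all $i$, such that $\{X_i,i\in B\}$ and $\{X_i,i\in B'\}$ are independent whenever $B$ and $B'$ are disjoint and no edge joins them.

This is the graph dependency of Chen and Shao (2004), Section 2.4.1. It is more restrictive than their conditions (LD1)–(LD4\*). Independence is the case $D=1$.

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_p$ for the $L^p$ norm. The letters $c,C$ denote positive absolute constants, and $C_r,C_v$ depend only on their subscripts. Couplings are constructed on an extension of the probability space.

### 2.1. The coupling inequality

Let the $X_i$ be centered random vectors in $\mathbb R^d$. Put $W=\sum_iX_i$ and $\Sigma=\operatorname{Cov}(W)$.

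**THEOREM 2.1.** *Assume (LD) and $|X_i|\le M$ for all $i$. For every $p\ge2$ there is $Z\sim N(0,\Sigma)$ such that, for all unit vectors $u$,*
$$\|\langle u,W-Z\rangle\|_p\le CD^5M\,p\,\min\{\sqrt{p\log n},\ \log n\}.\tag{2.1}$$

The vector $Z$ depends on $p$ but not on $u$. Summing the squares of (2.1) over a basis, with $p=2$, gives $\|\,|W-Z|\,\|_2\le CD^5M\sqrt{d\log n}$. This is the order obtained by Eldan, Mikulincer and Zhai (2020) for i.i.d. summands. Taking $p=2\vee\log N$ gives, for any $u_1,\dots,u_N$,
$$E\max_{k\le N}|\langle u_k,W-Z\rangle|\le CD^5M\max_k|u_k|\,\log n\,\log(2N).\tag{2.2}$$

The matrix $\Sigma$ may be singular, and it may be much smaller than $\sum_i\operatorname{Cov}(X_i)$, as in the example of Erickson (1974). For unbounded summands we have the following.

**THEOREM 2.2.** *Assume (LD) and $\mu=(\sum_iE|X_i|^q)^{1/q}<\infty$ for some $q\ge2$. Let $0<\delta<1$ and $N\ge1$. There is $Z\sim N(0,\Sigma)$ such that, for any unit vectors $u_1,\dots,u_N$, with probability at least $1-\delta$,*
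$$\max_{k\le N}|\langle u_k,W-Z\rangle|\le CD^5\mu\,\delta^{-1/q}\log n\,\log(2N/\delta).$$

### 2.2. The best coupling error for weighted sums

For a real $N\times n$ matrix $V$, define the factorization norm
$$\gamma_2(V)=\min\Big\{\max_k|u_k|\,\max_i|b_i|:\ V_{ki}=\langle u_k,b_i\rangle\text{ for all }k,i\Big\}.$$
It agrees with the hereditary discrepancy of $V$ up to factors of order $\log(2N)$ [Matoušek, Nikolov and Talwar (2020)]. Put
$$\Delta_D(V)=\sup_\xi\,\inf_\zeta\,E\max_k\Big|\sum_iV_{ki}(\xi_i-\zeta_i)\Big|.$$
The supremum is over centered real fields $\xi$ satisfying (LD) and $|\xi_i|\le1$. The infimum is over couplings of $\xi$ with a centered Gaussian field $\zeta$ having the same covariances.

**THEOREM 2.3.** *For every $V$ and $D$,*
$$\frac{c\,\gamma_2(V)}{\log n}\le\Delta_D(V)\le CD^5\gamma_2(V)\log n\,\log(2N).$$

The lower bound is proved with independent signs. Thus, up to logarithms, the error of strong approximation is the hereditary discrepancy, and bounded degree dependence does not increase it.

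### 2.3. Random fields

Let $\mathcal J=\{1,\dots,\ell\}^r$, so that $n=\ell^r$, and order $\mathcal J$ coordinatewise. The graph in (LD) need not be related to the geometry of $\mathcal J$.

**THEOREM 2.4.** *Let $\{\xi_i\}$ be a centered real field satisfying (LD) and $|\xi_i|\le M$. There is a centered Gaussian field $\{\zeta_i\}$ with the same covariances such that*
$$E\max_{k\in\mathcal J}\Big|\sum_{i\le k}(\xi_i-\zeta_i)\Big|\le C_rD^5M(\log n)^{r+2}.$$
*If the field is $m$-dependent, $m\ge1$, then $D^5$ may be replaced by $m^r$.*

*If we assume only $\|\xi_i\|_q\le M$ for some $q\ge2$, then for each $0<\delta<1$ there is a coupling under which the maximum is at most $C_rD^5M(n/\delta)^{1/q}\{\log(n/\delta)\}^{r+2}$ with probability at least $1-\delta$.*

### 2.4. Empirical processes

Let $\{\xi_i,i\in\mathcal J\}$ be random elements satisfying (LD), with arbitrary and possibly different distributions. For a countable class $\mathcal C$ of measurable sets, put
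$$\nu(A)=\sum_i\{I(\xi_i\in A)-P(\xi_i\in A)\},\qquad A\in\mathcal C.$$
Let $G$ denote a centered Gaussian process with the same covariance as $\nu$.

**THEOREM 2.5.** *Let the $\xi_i$ take values in $\mathbb R^r$, and let $\mathcal C$ consist of the orthants $\{x:x\le y\}$, $y\in\mathbb Q^r$. There is a coupling with*
$$E\sup_{A\in\mathcal C}|\nu(A)-G(A)|\le C_rD^5(\log n)^{r+2}.$$

**THEOREM 2.6.** *If $\mathcal C$ has Vapnik–Chervonenkis dimension at most $v$, where $v\ge2$, then there is a coupling with*
$$E\sup_{A\in\mathcal C}|\nu(A)-G(A)|\le C_vD^5n^{1/2-1/(2v)}(\log n)^2.$$

For i.i.d. samples, Massart (1989) and Rio (1994) obtained rates of this form under geometric conditions on the sets. Berthet and Mason (2006) treated general VC classes, with a larger power of $n$.

The power of $n$ in Theorem 2.6 cannot be lowered. Indeed, upper half-spaces in $\mathbb R^v$ have VC dimension $v$ and discrepancy of order at least $n^{1/2-1/(2v)}$ on suitable sets of $n$ points [Alexander (1990)]. Keeping each point of a subset independently with probability $1/2$ reduces the claim to the lower bound in Theorem 2.3.

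**REMARK 2.1.** We do not claim that the powers of $\log n$ and $D$ are optimal. For i.i.d. uniform samples in dimensions one and two, the classical bounds quoted in Section 1 are better than Theorem 2.5.

## 3. Variance and cumulant inequalities

Assume (LD), and let $\mathcal F_B=\sigma(X_i,i\in B)$. An *array* is a family $g=(g_i)$ of bounded real random variables with $g_i$ measurable with respect to $X_i$. Put $\|g\|_\infty=\max_i\|g_i\|_\infty$ and $\bar g=\sum_ig_i$. A *local sum* is a random variable of the form $\bar g$.

For a local sum $T=\sum_iT_i$ and a set $B\subset\mathcal J$, define
$$e(B)=\operatorname{Var}T-\operatorname{ess\,inf}\operatorname{Var}(T\mid\mathcal F_B).$$
By the law of total variance, $e(B)\ge0$.

**LEMMA 3.1.** *If $B_1,\dots,B_m$ are at pairwise graph distance at least $4$, then $\sum_ae(B_a)\le\operatorname{Var}T$.*

**PROOF.** Put $B=\bigcup_aB_a$ and $c_{ij}(B)=\operatorname{Cov}(T_i,T_j\mid\mathcal F_B)$. We claim that
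$$c_{ij}(B)-c_{ij}(\varnothing)=\sum_a\{c_{ij}(B_a)-c_{ij}(\varnothing)\}.\tag{3.1}$$
Say that $i$ touches $B_a$ if $A_i$ meets $B_a$. A vertex touches at most one of the sets.

Suppose first that, for some $a$, neither $i$ nor $j$ touches a set other than $B_a$. Then $\mathcal F_{\{i,j\}\cup B_a}$ is independent of $\mathcal F_{B\setminus B_a}$. Hence $c_{ij}(B)=c_{ij}(B_a)$, and $c_{ij}(B_b)=c_{ij}(\varnothing)$ for $b\ne a$.

Otherwise $i$ touches some $B_a$ and $j$ touches a different set. By the distance condition, $\{i\}\cup B_a$ and $\{j\}\cup(B\setminus B_a)$ are disjoint and not joined by an edge. Every covariance in (3.1) then vanishes. This proves the claim.

Summing (3.1) over $i$ and $j$ gives
$$0\le\operatorname{Var}(T\mid\mathcal F_B)=\operatorname{Var}T+\sum_a\{\operatorname{Var}(T\mid\mathcal F_{B_a})-\operatorname{Var}T\}.$$
The terms of the last sum are independent, so its essential infimum is $-\sum_ae(B_a)$. $\square$

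Let $\kappa$ denote a joint cumulant, and let $\tau(H)$ be the number of spanning trees of a graph $H$. We use the following inequality of Féray, Méliot and Nikeghbali (2016, Chapter 9). If $|\eta_l|\le1$ and $H$ is a dependency graph for $\eta_1,\dots,\eta_k$, then
$$|\kappa(\eta_1,\dots,\eta_k)|\le2^{k-1}\tau(H).\tag{3.2}$$

**PROPOSITION 3.1.** *For centered local sums $T,U$ and arrays $g^1,\dots,g^k$, $k\ge1$,*
$$|\kappa(T,U,\bar g^1,\dots,\bar g^k)|\le k!\,(CD)^kD^4\,\|T\|_2\|U\|_2\prod_l\|g^l\|_\infty.\tag{3.3}$$

**PROOF.** The cumulant is a symmetric bilinear form in $(T,U)$, so we may take $U=T$. We also assume $\|g^l\|_\infty\le1$.

For $I=(i_1,\dots,i_k)\in\mathcal J^k$, let $B_I$ be the set of its entries, and put
$$\eta_l=g^l_{i_l},\qquad\kappa_I=\kappa(T,T,\eta_1,\dots,\eta_k).$$
Let $H_I$ be the graph on $\{1,\dots,k\}$ that joins distinct $l,l'$ when $i_{l'}\in A_{i_l}$. It is a dependency graph for the $\eta_l$.

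*A bound for one tuple.* Let primes refer to an independent copy of the field, and put
$$\Lambda(\lambda)=\sum_l\lambda_l(\eta_l+\eta_l')-2\log E\exp\Big(\sum_l\lambda_l\eta_l\Big).$$
Then $\frac12E\{(T-T')^2e^{\Lambda(\lambda)}\}$ is the variance of $T$ under the measure tilted by $\sum_l\lambda_l\eta_l$. Therefore
$$\kappa_I=\tfrac12E\{(T-T')^2\Pi\},\qquad\Pi=\partial_{\lambda_1}\cdots\partial_{\lambda_k}e^{\Lambda(\lambda)}\big|_{\lambda=0},\qquad E\Pi=0.$$

Expand $\Pi$ as a sum over partitions of $\{1,\dots,k\}$ of products of derivatives of $\Lambda$. A singleton contributes a factor of modulus at most $4$. A larger block contributes $-2$ times its cumulant. By (3.2), $|\Pi|\le4^k\phi(I)$, where $\phi(I)$ is the number of spanning forests of $H_I$.

The variable $E\{\frac12(T-T')^2\mid\mathcal F_{B_I},\mathcal F'_{B_I}\}-\operatorname{Var}T$ has mean zero and is at least $-e(B_I)$. Its $L^1$ norm is therefore at most $2e(B_I)$. It follows that
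$$|\kappa_I|\le2\cdot4^k\phi(I)\,e(B_I).$$

Put $w(I)=\sum_{j,j'}\tau(H_{(I,j,j')})$. Expanding both copies of $T$ shows that $\kappa_I=0$ unless $H_{(I,j,j')}$ is connected for some $j,j'$. In that case each spanning forest of $H_I$ is contained in a spanning tree of $H_{(I,j,j')}$. Such a tree has $k+1$ edges, so $\phi(I)\le2^{k+1}w(I)$. In all cases,
$$|\kappa_I|\le4\cdot8^kw(I)\,e(B_I).\tag{3.4}$$

*Summation.* By Cayley's formula, the sum of $w(I)$ over all tuples with a given entry in a given position is at most $(k+2)^kD^{k+1}$. Call $I$ and $I'$ close if the distance between $B_I$ and $B_{I'}$ is at most $3$. At most $kD^3$ vertices lie within distance $3$ of $B_I$. The tuples close to $I$ thus have total weight at most
$$\Omega=k^2(k+2)^kD^{k+4}.$$

Give each tuple of positive weight an independent exponential variable of rate $w(I)$. Select $I$ if its variable is the smallest among the tuples close to it. This has probability at least $w(I)/\Omega$, and the selected sets $B_I$ satisfy the hypothesis of Lemma 3.1. Taking expectations in that lemma gives
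$$\sum_Iw(I)\,e(B_I)\le\Omega\operatorname{Var}T.$$
Together with (3.4), this proves (3.3). $\square$

We next pass to a Hilbert–Schmidt norm by means of the little Grothendieck theorem [see Pisier (2012), Section 5]. It states that a bounded linear map $\mathcal A$ from a real $L^\infty$ space to a Hilbert space satisfies
$$\sum_\beta|\mathcal Af_\beta|^2\le\frac\pi2\,\|\mathcal A\|^2\,\Big\|\sum_\beta f_\beta^2\Big\|_\infty\tag{3.5}$$
for every finite family $(f_\beta)$.

For a centered local sum $T$, let $K_k$ be the symmetric tensor with entries
$$K_k(\alpha_1,\dots,\alpha_k)=\kappa(T,W_{\alpha_1},\dots,W_{\alpha_k}),$$
where $W_\alpha$ is the $\alpha$th coordinate of $W$.

**PROPOSITION 3.2.** *Suppose that $|X_i|\le1$ and that $\Sigma$ is diagonal, with entries $\sigma_\alpha^2>0$. For $k\ge2$,*
$$\Big(\sum_{\alpha_1,\dots,\alpha_k}\sigma_{\alpha_1}^{-2}K_k(\alpha_1,\dots,\alpha_k)^2\Big)^{1/2}\le(k-1)!\,(CD)^{k-1}D^4\|T\|_2.$$

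**PROOF.** The arrays form an $L^\infty$ space. Consider the multilinear map
$$\mathcal A(g^2,\dots,g^k)=\big(\kappa(T,W_\alpha/\sigma_\alpha,\bar g^2,\dots,\bar g^k)\big)_{\alpha\le d}\in\mathbb R^d.$$
For a unit vector $y$, the local sum $\sum_\alpha y_\alpha W_\alpha/\sigma_\alpha$ has variance one. Proposition 3.1 therefore gives $\|\mathcal A\|\le(k-1)!(CD)^{k-1}D^4\|T\|_2$.

Let $f_\beta$ be the array of the $\beta$th coordinates of the $X_i$. Then $\bar f_\beta=W_\beta$ and $\|\sum_\beta f_\beta^2\|_\infty\le1$. By (3.5), the map
$$(g^3,\dots,g^k)\mapsto\big(\mathcal A(f_\beta,g^3,\dots,g^k)\big)_{\beta\le d}\in\mathbb R^{d^2}$$
has norm at most $(\pi/2)^{1/2}\|\mathcal A\|$. Repeating this step for each remaining argument proves the proposition. $\square$

## 4. Proof of Theorem 2.1

We may assume $M=1$. Since $W$ lies in the range of $\Sigma$, we may project every $X_i$ onto that range and choose a basis of eigenvectors. Thus $\Sigma$ is diagonal, with entries $\sigma_\alpha^2$ satisfying $0<\sigma_\alpha\le n$. Put
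$$L=\lceil2\log n\rceil\ge2,\qquad\theta=\frac{\varepsilon^2}{D^2pL},\tag{4.1}$$
where $\varepsilon\le1/4$ is a sufficiently small absolute constant.

We first derive a Stein identity of order $L$. The norm of $\nabla^kf(x)$ below is its norm as a multilinear form.

**LEMMA 4.1.** *Let $T=\langle a,W\rangle$ with $|a|=1$, and let $f$ be smooth. Then*
$$\Big|E\{Tf(W)\}-\sum_{k=1}^L\frac1{k!}E\langle K_k,\nabla^kf(W)\rangle\Big|\le n(CD)^{L+1}\mathcal N,\tag{4.2}$$
*where $\mathcal N=E\sup_{|x|\le4LD}\|\nabla^{L+1}f(W+x)\|$.*

**PROOF.** Use the notation
$$W^R=\sum_{j\notin R}X_j,\qquad Q^\circ=\{j:A_j\subset Q\},\qquad\delta_yf(x)=f(x+y)-f(x).$$
A *term of order $k$* is an expectation $E\Psi(W^R)$, together with a set $Q\supset R$ such that $|Q|\le(k+1)D$. Here $\Psi$ is an average of functions $b\,\delta_{y_1}\cdots\delta_{y_k}f$, with $|b|\le1$ and $|y_l|\le1$, taken with respect to an $\mathcal F_{Q^\circ}$-measurable random probability measure on $(b,y_1,\dots,y_k)$. Give the term the weight
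$$\omega=\exp\{(2|Q|-|R|)/D\}\ge1.$$

For each $i$, the expectation $E\{\langle a,X_i\rangle f(W)\}$ is a term of order $0$, with $R=\varnothing$ and $Q=A_i$. Its weight is at most $e^2$.

*One step of the expansion.* Given a term, list $Q=\{j_1,\dots,j_q\}$ so that $R=\{j_1,\dots,j_r\}$, and put $R_h=\{j_1,\dots,j_h\}$. Let $\bar\Psi(x)=E\Psi(x)$. By (LD), $\Psi$ is independent of $W^Q$, so $E\Psi(W^Q)=E\bar\Psi(W^Q)$. Telescoping on both sides of this equality gives
$$E\Psi(W^R)=E\bar\Psi(W)+\sum_{h=r+1}^qE(\delta_{X_{j_h}}\Psi)(W^{R_h})-\sum_{h=1}^qE(\delta_{X_{j_h}}\bar\Psi)(W^{R_h}).\tag{4.3}$$
Every summand is a term of order $k+1$. In the first sum, take $Q\cup A_{j_h}$ as the new set $Q$; the weight is then at most $e^2\omega e^{-(h-r)/D}$. In the second sum, take $R_h\cup A_{j_h}$; the weight is then at most $e^2\omega e^{-(q-h)/D}$. The new terms have total weight at most $e^2(2D+1)\omega\le23D\omega$.

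*Iteration.* Apply (4.3) repeatedly until order $L+1$ is reached. For each $k$, at most $ne^2(23D)^k$ terms of order $k$ arise.

A term of order $L+1$ is at most $\mathcal N$ in modulus, because $|R|+L+1\le4LD$. An expression $E\bar\Psi(W)$ of order $k\le L$ is an integral of $Ef(W+y)$ against a deterministic signed measure on $\{|y|\le L\}$ of total variation at most $2^k$. Taylor expansion to order $L$ leaves an error of at most
$$2^L\frac{L^{L+1}}{(L+1)!}\,\mathcal N\le(2e)^{L+1}\mathcal N.$$
We obtain (4.2) with the sum replaced by $\sum_{k=0}^LE\langle K_k',\nabla^kf(W)\rangle/k!$, for some symmetric tensors $K_k'$ that do not depend on $f$.

*Identification of the tensors.* For polynomials of degree at most $L$, we have $\mathcal N=0$, so this expansion is an identity. The same identity holds with the tensors $K_k$, where $K_0=ET=0$. This is seen by comparing coefficients of $\lambda$ in
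$$E\{Te^{\langle\lambda,W\rangle}\}=Ee^{\langle\lambda,W\rangle}\sum_{k\ge0}\frac{\langle K_k,\lambda^{\otimes k}\rangle}{k!}.$$
Induction on the degree gives $K_k'=K_k$. $\square$

**PROPOSITION 4.1.** *Let $P$ be a diagonal matrix with entries $0\le P_\alpha\le\theta$, and let $g\sim N(0,P)$ be independent of the field. Put*
$$Y=PW+g,\qquad\rho=E(W-\Sigma g\mid Y),\qquad w=\max_\alpha P_\alpha\sigma_\alpha.$$
*For every $a\in\mathbb R^d$,*
$$\|\langle a,\rho\rangle\|_p\le CD^5p\,w\,|\Sigma^{1/2}a|+|a|/n.\tag{4.4}$$

**PROOF.** Assume $|a|=1$ and put $T=\langle a,W\rangle$, so that $\|T\|_2=|\Sigma^{1/2}a|$. Let $p'$ be the exponent conjugate to $p$. By duality, it suffices to bound $E\{(T-\langle\Sigma a,g\rangle)F(Y)\}$ for bounded measurable $F$ with $\|F(Y)\|_{p'}\le1$.

Put $f(x)=EF(Px+g)$ and $\mathcal E(x)=\exp\{\langle g,x\rangle-\frac12x^{\mathsf T}Px\}$. Translation of the Gaussian measure gives
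$$f(x_0+x)=E\{F(Px_0+g)\,\mathcal E(x)\}.\tag{4.5}$$
Hence $E\nabla^kf(W)=E\{F(Y)\nabla^k\mathcal E(0)\}$. Define
$$R_k=\frac1{k!}\langle K_k,\nabla^k\mathcal E(0)\rangle.$$
Then $R_1=\langle\Sigma a,g\rangle$, and Lemma 4.1 gives
$$|E\{(T-\langle\Sigma a,g\rangle)F(Y)\}|\le\sum_{k=2}^L\|R_k\|_p+n(CD)^{L+1}\mathcal N.\tag{4.6}$$

*The main terms.* The variable $R_k$ belongs to the $k$th Gaussian chaos, and
$$ER_k^2=\frac1{k!}\sum_{\alpha_1,\dots,\alpha_k}P_{\alpha_1}\cdots P_{\alpha_k}K_k(\alpha_1,\dots,\alpha_k)^2.$$
By the definition of $w$,
$$P_{\alpha_1}\cdots P_{\alpha_k}\le\frac{\theta^{k-2}w^2}{\sigma_{\alpha_1}\sigma_{\alpha_2}}\le\frac{\theta^{k-2}w^2}2\big(\sigma_{\alpha_1}^{-2}+\sigma_{\alpha_2}^{-2}\big).$$
Now use the symmetry of $K_k$, Proposition 3.2 and the hypercontractive inequality $\|R_k\|_p\le p^{k/2}\|R_k\|_2$. Since $(k-1)!/\sqrt{k!}\le L^{(k-2)/2}$ for $2\le k\le L$, we get
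$$\|R_k\|_p\le CD^5p\,w\,\|T\|_2\big(CD\sqrt{p\theta L}\big)^{k-2}=CD^5p\,w\,\|T\|_2\,(C\varepsilon)^{k-2}.$$
For small $\varepsilon$, summation over $k$ gives the first term in (4.4).

*The remainder.* Put $k=L+1$ and $t=\{k/(p\theta)\}^{1/2}$. By (4.1), $t\ge4LD$. For complex vectors $z$ with $|z|\le2t$,
$$\|\mathcal E(z)\|_p\le e^{p\theta|z|^2/2}\le e^{2k}.$$
Let $|x|\le t$ and $|y|=1$. By (4.5), the function $\lambda\mapsto f(x_0+x+\lambda y)$ is entire. Apply Hölder's inequality and Cauchy's estimate on the circle $|\lambda|=t$. Polarization, which costs a factor $k^k/k!$, then gives
$$\|\nabla^kf(x_0+x)\|\le(e^2k/t)^k\,\|F(Px_0+g)\|_{p'}.$$
Average over $x_0=W$ and use Jensen's inequality. We find
$$\mathcal N\le(e^2\sqrt{kp\theta})^k\le(C\varepsilon/D)^{L+1}.$$
For small $\varepsilon$, the last term of (4.6) is at most $ne^{-L}\le1/n$. $\square$

**PROOF OF THEOREM 2.1.** *Construction of $Z$.* Put
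$$P_s=(\theta^{-1}I+s^{-1}\Sigma^{1/2})^{-1},\qquad\Gamma_s=(\Sigma^{-1}+P_s)^{-1}.$$
These matrices are diagonal, and $P_s$ increases smoothly from $P_0=0$ to $P_\infty=\theta I$. A dot denotes the derivative in $s$.

Let $\beta$ be a standard Brownian motion in $\mathbb R^d$, independent of the field. Define
$$g_s=\int_0^s\dot P_t^{1/2}\,d\beta_t,\qquad Y_s=P_sW+g_s.$$
Let $(\mathcal G_s)$ be the filtration generated by $Y$, and put $m_s=E(W\mid\mathcal G_s)$. Given $W=x$, the likelihood of the path up to time $s$ is $\exp\{\langle x,Y_s\rangle-\frac12x^{\mathsf T}P_sx\}$. Hence $m_s=E(W\mid Y_s)$. It follows that
$$\rho_s:=E(W-\Sigma g_s\mid\mathcal G_s)=(I+\Sigma P_s)m_s-\Sigma Y_s\tag{4.7}$$
is the vector of Proposition 4.1 with $P=P_s$. The increments of $g$ after time $s$ are independent of $\mathcal G_s$. Therefore $(\rho_s)$ is a martingale, with $\rho_0=0$.

By the innovation theorem [Liptser and Shiryaev (2001), Chapter 7],
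$$dY_s=\dot P_sm_s\,ds+\dot P_s^{1/2}\,d\hat\beta_s,$$
where $\hat\beta$ is a standard Brownian motion. We have $\dot\Gamma=-\Gamma\dot P\Gamma$, and (4.7) gives $m_s-\Gamma_sY_s=(I+\Sigma P_s)^{-1}\rho_s$. Consequently,
$$d(\Gamma_sY_s)=\Gamma_s\dot P_s^{1/2}\,d\hat\beta_s+Q_s\rho_s\,ds,\qquad Q_s=\Gamma_s\dot P_s(I+\Sigma P_s)^{-1}.$$

Let $Z'\sim N(0,\Gamma_\infty)$ be independent of everything else, and set
$$Z=\int_0^\infty\Gamma_s\dot P_s^{1/2}\,d\hat\beta_s+Z'.$$
The integral is Gaussian with covariance $\int_0^\infty\Gamma\dot P\Gamma\,ds=\Sigma-\Gamma_\infty$. Thus $Z\sim N(0,\Sigma)$. Since $Y_\infty=\theta W+g_\infty$,
$$W-Z=(I+\theta\Sigma)^{-1}W-\Gamma_\infty g_\infty-Z'+\int_0^\infty Q_s\rho_s\,ds.\tag{4.8}$$

*The first three terms.* Fix a unit vector $u$. The Gaussian variables $\langle u,\Gamma_\infty g_\infty\rangle$ and $\langle u,Z'\rangle$ have variance at most $1/\theta$.

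The local sum $T=\langle u,(I+\theta\Sigma)^{-1}W\rangle$ also has variance at most $1/\theta$, and its summands are bounded by one. Proposition 3.1 applied to its cumulants gives
$$\log Ee^{\lambda T}\le D^4\lambda^2/\theta\qquad\text{for }|\lambda|\le c/D.$$
For small $\varepsilon$ we may take $\lambda=\pm\sqrt{p\theta}/D^2$. This gives $Ee^{|\lambda T|}\le2e^p$, and so $\|T\|_p\le CD^2\sqrt{p/\theta}$. By (4.1), the first three terms of (4.8) contribute at most
$$CD^3p\sqrt{\log n}.\tag{4.9}$$

*The integral.* Put $a_s=Q_su$. The entry of $Q_s$ corresponding to $\sigma=\sigma_\alpha$ is
$$\frac{\sigma^3}{(s\theta^{-1}+\sigma+s\sigma^2)^2}.$$
Since $\theta\le1$ and $\sigma\le n$,
$$|\Sigma^{1/2}a_s|\le n^2\wedge s^{-2},\qquad|a_s|\le n\wedge s^{-2},\qquad\max_\alpha(P_s)_\alpha\sigma_\alpha\le s\wedge n.\tag{4.10}$$

Let $s_0=0$ and $s_j=2^{j-1}/n$ for $1\le j\le J$, where $J$ is the first index with $s_J\ge n$. Put $s_{J+1}=\infty$, and note that $J\le C\log n$. Then
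$$\int_0^\infty\langle a_s,\rho_s\rangle\,ds=\sum_{j=0}^Jd_j,\qquad d_j=\int_{s_j}^\infty\langle a_s,\rho_{s\wedge s_{j+1}}-\rho_{s_j}\rangle\,ds.$$
Each $d_j$ is $\mathcal G_{s_{j+1}}$-measurable and satisfies $E(d_j\mid\mathcal G_{s_j})=0$. By Proposition 4.1 and (4.10),
$$\|d_j\|_p\le CD^5p\,(s_{j+1}\wedge n)(s_j^{-1}\wedge n)+Cn^{-1/2}\le CD^5p.$$

The triangle inequality bounds $\|\sum_jd_j\|_p$ by $CD^5p\log n$. The martingale inequality $\|\sum_jd_j\|_p^2\le(p-1)\sum_j\|d_j\|_p^2$ [Rio (2009)] bounds it by $CD^5p\sqrt{p\log n}$. Together with (4.8) and (4.9), these estimates prove (2.1). $\square$

## 5. Proofs of Theorems 2.2–2.6

We repeatedly use the following standard fact. If $Z$ has the law of $h(\zeta)$, where $h$ is measurable and $\zeta$ takes values in a Polish space, then $\zeta$ can be realized so that $h(\zeta)=Z$. One simply draws $\zeta$ from its conditional law given $h(\zeta)$.

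Note also that (LD) gives $\operatorname{Var}(\sum_iT_i)\le D\sum_i\operatorname{Var}T_i$ for square integrable functions $T_i$ of $X_i$.

**PROOF OF THEOREM 2.2.** Put $M=\mu(2/\delta)^{1/q}$ and $p=2\vee\log(2N/\delta)$. Write $W=W'+W''$, where $W'$ is the centered sum of the vectors $X_iI(|X_i|\le M)$.

Couple $W'$ with a Gaussian vector $Z'$ by Theorem 2.1. Extend $Z'$ to a centered Gaussian pair $(Z',Z'')$ with the covariance of $(W',W'')$. Then $Z=Z'+Z''\sim N(0,\Sigma)$.

For a unit vector $u$,
$$\operatorname{Var}\langle u,Z''\rangle\le D\sum_iE|X_i|^2I(|X_i|>M)\le DM^2.$$
Hence $\|\langle u,W'-Z\rangle\|_p\le CD^5Mp\log n$. By Markov's inequality, $\max_k|\langle u_k,W'-Z\rangle|$ exceeds $e$ times this bound with probability at most $Ne^{-p}\le\delta/2$.

Outside a further event of probability at most $\delta/2$, we have $|X_i|\le M$ for all $i$. In that case
$$|W''|\le\sum_iE|X_i|I(|X_i|>M)\le M.$$
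The theorem follows. $\square$

**PROOF OF THEOREM 2.3.** Take an optimal factorization $V_{ki}=\langle u_k,b_i\rangle$ and apply (2.2) to $X_i=\xi_ib_i$. The vector $Z$ has the law of $\sum_i\zeta_ib_i$, so it can be realized in that form. This proves the upper bound.

For the lower bound, let $V'$ be a nonsingular $k\times k$ submatrix of $V$. Let the $\xi_i$ be independent symmetric signs on the columns of $V'$, and zero elsewhere. Suppose that some coupling has expected error $h$. With probability at least $1/2$, the vector $V'\zeta$ lies in one of $2^k$ fixed cubes of side $4h$. Its density is at most $1/|\det V'|$, so
$$\frac12\le\frac{(8h)^k}{|\det V'|}.$$
Thus $h\ge|\det V'|^{1/k}/16$. Matoušek, Nikolov and Talwar (2020) proved that
$$\gamma_2(V)\le C\log(1+\operatorname{rank}V)\,\max_k\max_{V'}|\det V'|^{1/k}.$$
The lower bound follows. $\square$

**PROOF OF THEOREM 2.4.** Put $h=1+\lfloor\log_2\ell\rfloor$, and consider the dyadic intervals of lengths $1,2,\dots,2^{h-1}$. Each set $\{1,\dots,k\}$ with $k\le\ell$ is a disjoint union of at most $h$ of them, and each point belongs to $h$ of them. Taking products of these intervals gives a factorization
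$$I(i\le k)=\langle u_k,b_i\rangle,\qquad|u_k|,\,|b_i|\le h^{r/2},\qquad i,k\in\mathcal J.\tag{5.1}$$

Apply (2.2), or Theorem 2.2 in the unbounded case, to $X_i=\xi_ib_i$ with $N=n$. For an $m$-dependent field, first add the $X_i$ within cubes of side $m$, including a zero summand if there is only one cube. The resulting vectors satisfy (LD) with $D=3^r$ and are bounded by $m^rMh^{r/2}$. $\square$

For the last two theorems we use Haussler's (1995) bound. A class of VC dimension at most $v$ has an $\epsilon$-net in $L^1(Q)$ with at most $C_v\epsilon^{-v}$ members, for every probability measure $Q$ and every $0<\epsilon\le1$.

Let $\bar P$ be the average of the laws of the $\xi_i$. For a finite class $\mathcal C_0$, let $\gamma_2(\mathcal C_0)$ be the factorization norm of its incidence matrix. The columns of this matrix are the atoms of the algebra generated by $\mathcal C_0$.

**LEMMA 5.1.** *Let $\mathcal C$ have VC dimension at most $v$. Let $\mathcal C_0\subset\mathcal C$ be a finite $\epsilon$-net in $L^1(\bar P)$, where $\epsilon\ge1/n$. There is a coupling with*
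$$E\sup_{\mathcal C}|\nu-G|\le CD^5\gamma_2(\mathcal C_0)\log n\,\log(2|\mathcal C_0|)+C_vD\sqrt{n\epsilon}\,\log n.$$

**PROOF.** Write $I(x\in A)=\langle u_A,b(x)\rangle$ for $A\in\mathcal C_0$, using an optimal factorization. Apply (2.2) to $X_i=b(\xi_i)-Eb(\xi_i)$, and extend the resulting Gaussian vector to the process $G$. This gives the first term.

For $A\in\mathcal C$, choose $\pi A\in\mathcal C_0$ with $\bar P(A\triangle\pi A)\le\epsilon$. It remains to bound the oscillations of $G$ and $\nu$ between $A$ and $\pi A$.

Since $\operatorname{Var}\{G(A)-G(A')\}\le Dn\bar P(A\triangle A')$, Dudley's entropy bound and Haussler's bound give
$$E\sup_A|G(A)-G(\pi A)|\le C_v\sqrt{Dn\epsilon\log n}.$$

For $\nu$, color the graph properly with $D$ colors. The variables in a color class $B$ are independent. Put
$$\Xi=\sup_A\sum_{i\in B}I(\xi_i\in A\triangle\pi A).$$
By Sauer's lemma, the pairs $(A,\pi A)$ have at most $(n+1)^{2v}$ traces on the sample. Symmetrization and the maximal inequality for finitely many Rademacher sums give
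$$E\Xi\le n\epsilon+C_v\sqrt{E\Xi\,\log n},$$
so that $E\Xi\le C_v(n\epsilon+\log n)$. The same two inequalities bound the expected contribution of $B$ to $\sup_A|\nu(A)-\nu(\pi A)|$ by
$$C_v\sqrt{E\Xi\,\log n}\le C_v\sqrt{n\epsilon}\,\log n.$$
Summing over the colors completes the proof. $\square$

**PROOF OF THEOREM 2.5.** The orthants have VC dimension $r$. For each coordinate $l$, choose a maximal family of sets $\{x:x_l\le y\}$, with $y$ rational, whose $\bar P$-measures differ pairwise by more than $1/n$. This family is nested and has at most $n$ members.

The intersections of one set from each family form an $(r/n)$-net $\mathcal C_0$, with $|\mathcal C_0|\le n^r$. After deletion of repeated rows and columns, its incidence matrix is a submatrix of $(I(i\le k))$ with $i,k\in\{1,\dots,n+1\}^r$. By (5.1), $\gamma_2(\mathcal C_0)\le C_r(\log n)^r$. Now apply Lemma 5.1. $\square$

**PROOF OF THEOREM 2.6.** Take $\epsilon=n^{-1/v}$ and an $\epsilon$-net $\mathcal C_0$ with $N\le C_vn$ members. Let $V$ be its incidence matrix. By Lemma 5.1, it suffices to prove that
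$$\gamma_2(V)\le C_vN^{1/2-1/(2v)}.\tag{5.2}$$
We use the dual formula [see Matoušek, Nikolov and Talwar (2020)]
$$\gamma_2(V)=\max_{P,Q}\big\|\operatorname{diag}(P)^{1/2}\,V\operatorname{diag}(Q)^{1/2}\big\|_{\mathrm{tr}}.$$
Here $P$ and $Q$ range over probability vectors on the rows and the columns, and $\|\cdot\|_{\mathrm{tr}}$ is the trace norm.

Fix $P$ and $Q$. Form $V_j$ by replacing each row of $V$ by a nearest member of a $2^{-j}$-net in $L^1(Q)$. By Haussler's bound, the nets can be chosen so that $\operatorname{rank}V_j\le C_v2^{jv}$. After weighting by $P^{1/2}$ and $Q^{1/2}$, the matrix $V-V_j$ has Hilbert–Schmidt norm at most $2^{-j/2}$.

The trace norm is at most the Hilbert–Schmidt norm times the square root of the rank. Take $J=\lceil v^{-1}\log_2N\rceil$ and write
$$V=V_0+\sum_{j=1}^J(V_j-V_{j-1})+(V-V_J).$$
The weighted trace norm of $V$ is then at most
$$C_v\sum_{j=0}^J2^{j(v-1)/2}+\sqrt N\,2^{-J/2}\le C_vN^{1/2-1/(2v)}.$$
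This proves (5.2) and the theorem. $\square$
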